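# The telescope conjecture for module categories is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the Krause–Solberg telescope conjecture for module categories. Over every field there is a local symmetric algebra of dimension 32 whose stable module category has a nonzero smashing subcategory with no nonzero compact object. The same happens for stable module categories of finite groups, and for the derived category of a poset with nine elements. The conjecture also fails over a commutative artinian Gorenstein ring. Finally, we construct a cotilting module over a finite-dimensional algebra which is not of cofinite type and whose heart is not locally finitely generated.

## 1. Introduction

Bazzoni, Herzog, Příhoda, Šaroch and Trlifaj [BHPST] study when a structure on a module category that is compatible with direct limits must come from finitely presented modules. They show that over a finite-dimensional algebra the heart of a 1-tilting module is a module category as soon as it is Grothendieck, and they give counterexamples over other rings. The central conjecture of this kind for finite-dimensional algebras is the following.

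**Telescope conjecture for module categories** ([KS, Conjecture 7.9]; see [AST]). *Let $R$ be an artin algebra and $(\mathcal A,\mathcal B)$ a complete hereditary cotorsion pair with both classes closed under direct limits. Then every module in $\mathcal A$ is a direct limit of finitely generated modules in $\mathcal A$.*

The name comes from the telescope conjecture for a compactly generated triangulated category, which says that every smashing subcategory is generated by compact objects. For self-injective $R$, the first conjecture implies the second for the stable module category $\operatorname{StMod}R$ [KS].

### Previous results

The Krause–Solberg conjecture is known:

- for tilting cotorsion pairs [BH, BS];
- when $\mathcal B$ has bounded injective dimension [AST];
- for algebras with vanishing transfinite radical [St1].

Šaroch and Šťovíček [SS] proved that such a pair is always generated by countably presented modules. Benson, Iyengar and Krause [BIK] proved the triangulated conjecture for tensor ideals of $\operatorname{StMod}kG$, and hence without restriction for $p$-groups. To our knowledge, no counterexample was known, either to the Krause–Solberg conjecture or to the triangulated conjecture for $\operatorname{StMod}R$.

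For derived categories, the triangulated conjecture holds over commutative noetherian rings [N1] and hereditary rings [KSt]. Keller [Ke] found a non-noetherian ring with a nonzero smashing subcategory containing no nonzero compact object. Recently Frolov [Fr, Theorem 1.3] showed that the conjecture can fail for a smooth and proper category.

Cotilting modules over commutative noetherian rings are of cofinite type [APST], as are 1-cotilting modules over artin algebras [GT, Chapter 15]. Bazzoni [Ba] gave counterexamples over non-noetherian valuation domains.

### New results

Let $k$ be any field. Call a smashing subcategory **compact-free** if it is nonzero and contains no nonzero compact object. This is the strongest way in which the telescope conjecture can fail.

**Theorem A.** *There are a local symmetric $k$-algebra $R$ of dimension 32 and a complete hereditary cotorsion pair $(\mathcal A,\mathcal B)$ of $R$-modules such that:*

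1. *both classes are closed under direct limits;*
2. *$\mathcal A$ contains non-projective modules;*
3. *every finitely generated module in $\mathcal A$ is projective.*

*Thus the Krause–Solberg conjecture is false. The image of $\mathcal A$ in $\operatorname{StMod}R$ is a compact-free smashing subcategory.*

**Theorem B.** *Each of the following categories has a compact-free smashing subcategory.*

1. *$D(k\mathcal P)$, for a certain poset $\mathcal P$ with nine elements.*
2. *$D(\Gamma^{\otimes7})$, for any bound quiver algebra $\Gamma$ whose quiver has an arrow that is not a loop. This includes $D(\operatorname{Qcoh}(\mathbb P^1_k)^7)$.*
3. *$\operatorname{StMod}(\Gamma^{\otimes7}\otimes\Gamma')$, if moreover $\Gamma$ is self-injective and $\Gamma'$ is a non-semisimple finite-dimensional self-injective algebra.*

**Corollary.** *Let $k$ be algebraically closed of characteristic $p$, let $G$ be a finite group, and let $n\ge8$. The telescope conjecture holds for $\operatorname{StMod}k[G^n]$ if and only if $G$ is $p$-nilpotent.*

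For example, it fails for $(S_3)^8$ in characteristic 3. So the restriction to tensor ideals in [BIK] cannot be removed.

**Theorem C.** *Over the incidence algebra of a certain poset with 18 elements, there is a cotilting module that is not of cofinite type. Its heart, a Grothendieck category derived equivalent to the algebra, has a nonzero object with no nonzero finitely generated subobject.*

**Theorem D.** *There is a finite-dimensional commutative Gorenstein local $k$-algebra $R$ for which both the Krause–Solberg conjecture and the telescope conjecture for $\operatorname{StMod}R$ fail.*

We do not know whether the subcategory in Theorem D can be chosen compact-free. For comparison, Section 8 proves the analogous conjecture for torsion pairs, [BHPST, Conjecture 1.9].

Theorems A–C rest on one object: a continuous chain $X$ of vector spaces, with transition maps of finite rank, that fits into an exact sequence $0\to X\to X^3\to X\to0$. Finite rank gives the smashing property. The exact sequence excludes finite objects, because $3h\le2h$ forces $h=0$.

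Chains with maps of finite rank are the q-tame persistence modules of [CSGO]. The link between infinitely factorizable maps and smashing subcategories is due to Krause [Kr1]; see also [St1, Ef]. Theorem D uses a different method, which adapts Keller's Nakayama argument [Ke] and the encoding of finite presentations in [NRS].

## 2. Preliminaries

Modules are left modules unless stated otherwise, and $\otimes=\otimes_k$. We write $\operatorname{Loc}(\mathcal S)$ for the localizing subcategory generated by $\mathcal S$. A localizing subcategory $\mathcal X$ is *smashing* if its inclusion has a right adjoint and $\mathcal X^\perp$ is closed under coproducts.

We use these standard facts about compactly generated triangulated categories (see [Kr2] for the first two).

- **(S1)** The inclusion of a localizing subcategory generated by a set has a right adjoint.
- **(S2)** An exact functor preserving coproducts and compact objects has a right adjoint that preserves coproducts.
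- **(S3)** Let $R$ be a finite-dimensional self-injective algebra. Complete resolutions identify $\operatorname{StMod}R$ with the homotopy category of acyclic complexes of projectives. Up to isomorphism, the compact objects are the finite-dimensional modules.

The next lemma is part of [KS, §7]. We include a proof.

**Lemma 2.1.** *Let $R$ be as in (S3) and let $\mathcal X\subseteq\operatorname{StMod}R$ be smashing. Let $\mathcal A$ and $\mathcal B$ be the classes of modules in $\mathcal X$ and $\mathcal X^\perp$. Then $(\mathcal A,\mathcal B)$ is a complete hereditary cotorsion pair, and $\mathcal A$ is closed under direct limits.*

*Proof.* The first assertion follows from $\operatorname{Ext}^i_R(A,B)=\underline{\operatorname{Hom}}(A,\Sigma^iB)$ for $i\geq 1$ and the localization triangles.

For the second, it suffices to treat a continuous well-ordered system $(A_\alpha)$ in $\mathcal A$. We build a continuous chain of inclusions $(A'_\alpha)$ and compatible epimorphisms $A'_\alpha\to A_\alpha$ with projective kernels. Put $A'_0=A_0$. Embed $A'_\alpha$ diagonally in $A'_{\alpha+1}=A_{\alpha+1}\oplus E(A'_\alpha)$, where $E$ denotes the injective hull. At limit ordinals take unions; the kernel is then a direct limit of projectives, hence projective.

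All $A'_\alpha$ and $A'_{\alpha+1}/A'_\alpha$ lie in $\mathcal A$. By Eklof's lemma so does their union. The module $\varinjlim A_\alpha$ is a quotient of this union by a projective submodule, so it lies in $\mathcal A$. ∎

## 3. Tame chains

A **tame chain** over a $k$-algebra $U$ is a functor $r\mapsto M_r$ from $(\mathbb R,\le)$ to $U$-modules such that:

- $M_r\to M_s$ has finite-dimensional image whenever $r<s$;
- $M_s=\varinjlim_{r<s}M_r$ for every $s$.

**Lemma 3.1.** *Let $M$ be a tame chain over a finite-dimensional algebra $U$. Let $\mathcal T$ be $D(U)$ with $U$ of finite global dimension, or $\operatorname{StMod}U$ with $U$ self-injective. Then $\mathcal X=\operatorname{Loc}(M_r:r\in\mathbb R)$ is smashing. In the second case, the class of modules in $\mathcal X^\perp$ is closed under direct limits.*

*Proof.* Let $B$ be a coproduct of objects of $\mathcal X^\perp$ or, in the second case, a direct limit of modules in $\mathcal X^\perp$. By (S1) it suffices to show that $B\in\mathcal X^\perp$.

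Let $r<s$, and let $C$ be the image of $M_r\to M_s$. Since $C$ is finite-dimensional, every morphism $C\to\Sigma^iB$ in $\mathcal T$ factors through an object of $\mathcal X^\perp$. Hence the restriction map
$$\mathcal T(M_s,\Sigma^iB)\longrightarrow\mathcal T(M_r,\Sigma^iB)$$
is zero for all $i$. Now consider the exact sequence
$$0\to\bigoplus_{n\ge1}M_{s-1/n}\xrightarrow{\,1-\mathrm{shift}\,}\bigoplus_{n\ge1}M_{s-1/n}\to M_s\to0 .$$
Its first map induces the identity on $\mathcal T(-,\Sigma^iB)$ for all $i$. Therefore $\mathcal T(M_s,\Sigma^iB)=0$. ∎

**Lemma 3.2.** *There is a tame chain $X$ of vector spaces with $X_1\ne0$ and an exact sequence of chains*
$$0\to X\xrightarrow{\ \alpha\ }X^3\xrightarrow{\ \beta\ }X\to0.\tag{1}$$

*Proof.* For an interval $I=(a,b]$, let $k_I$ be the chain with value $k$ on $I$, value $0$ elsewhere, and identity maps within $I$. It is tame. For $a<m<b$ there is an exact sequence
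$$0\to k_{(m,b]}\to k_{(a,b]}\to k_{(a,m]}\to0 .$$

Let $\mathcal I_n$ be the set of intervals $(j/2^n,(j+1)/2^n]$ with $0\le j<2^n$, and put
$$W=\bigoplus_{n\ge0}\ \bigoplus_{I\in\mathcal I_n}(k_I)^{2^n}.$$
Cutting every interval at its midpoint gives an exact sequence
$$0\to W^+\to W\to W^-\to0,\tag{2}$$
where $W^+$ is the sum of the right halves and $W^-$ the sum of the left halves. For $n\geq1$, each interval of $\mathcal I_n$ occurs in $W^+\oplus W^-$ with multiplicity $2^{n-1}$. Writing $P=k_{(0,1]}$, we obtain
$$W\cong P\oplus(W^+\oplus W^-)^2.$$

Put $X=P\oplus W^+\oplus W^-$. Add to (2) the split exact sequence with left term $P\oplus W^-$ and right term $P\oplus W^+$. The result is (1).

Two distinct real numbers lie together in only finitely many of our intervals, and each interval has finite multiplicity. So $X$ is tame. ∎

## 4. Proof of Theorem A

**The algebra.** Let $S$ be the local algebra with basis $1,x_1,x_2,x_3,y_1,y_2,y_3,w$, where
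$$x_1y_1=x_2y_2=x_3y_3=w$$
and all other products of two non-identity basis elements are zero. Let $T=S\ltimes\operatorname{Hom}_k(S,k)$ be the trivial extension. It has $S$ both as a subalgebra and as a quotient. Put
$$R=T\otimes k[\epsilon]/(\epsilon^2).$$
This algebra is local and symmetric, of dimension 32. An $R$-module is a $T$-module with a square-zero endomorphism $\epsilon$. For a vector space with a square-zero endomorphism, we write $H$ for its kernel modulo its image.

**The chain.** Let $\alpha_i,\beta_i\in\operatorname{End}(X)$ be the components of the maps in (1). Put $M_r=T\otimes X_r$, with
$$\epsilon(t\otimes v)=\sum_{i=1}^3\bigl(tx_i\otimes\alpha_iv+ty_i\otimes\beta_iv\bigr).$$
Then $\epsilon^2(t\otimes v)=tw\otimes\sum_i\beta_i\alpha_iv=0$. So $M$ is a tame chain of $R$-modules.

By Lemmas 3.1 and 2.1, $\mathcal X=\operatorname{Loc}(M_r:r\in\mathbb R)$ is smashing, and it gives a complete hereditary cotorsion pair $(\mathcal A,\mathcal B)$ with both classes closed under direct limits. The module $M_1\in\mathcal A$ is not projective, because $\epsilon$ acts as zero on $k\otimes_TM_1=X_1\ne0$.

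**A constraint on $\mathcal A$.** The span of $y_1,y_2,y_3$ is a right ideal of $S$. Let $L$ be the quotient of $S$ by it, regarded as a right $T$-module. It has basis $1,x_1,x_2,x_3,w$, and there are exact sequences
$$0\to\operatorname{rad}L\to L\to k\to0,\qquad 0\to k\to\operatorname{rad}L\to k^3\to0.\tag{3}$$

Let $\mathcal Z$ be the class of $R$-modules $N$ that are free over $T$ and satisfy $H(L\otimes_TN)=0$. It contains the projectives and is closed under direct sums and summands. If two terms of a short exact sequence are $T$-free, then so is the third and the sequence splits over $T$, since $T$ is local and self-injective. Hence $\mathcal Z$ has the two-out-of-three property, and it defines a localizing subcategory of $\operatorname{StMod}R$.

The space $L\otimes_TM_r=X_r\oplus X_r^3\oplus X_r$, with its differential $\epsilon$, is exactly the sequence (1) evaluated at $r$. Thus $M_r\in\mathcal Z$ for all $r$, and so $\mathcal A\subseteq\mathcal Z$.

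**Finitely generated modules in $\mathcal Z$ are free.** Let $N\in\mathcal Z$ be finitely generated. Put $\bar N=k\otimes_TN$ and $h=\dim H(\bar N)$. Tensor the sequences (3) with $N$ and take homology. The first gives $\dim H(\operatorname{rad}L\otimes_TN)=h$. The second gives an exact sequence
$$H(\operatorname{rad}L\otimes_TN)\to H(\bar N)^3\to H(\bar N).$$
Hence $3h\le2h$. So $h=0$, and $\bar N$ is free over $k[\epsilon]/(\epsilon^2)$.

A free $R$-resolution of $N$ splits over $T$. Applying $k\otimes_T-$ therefore yields a free resolution of $\bar N$, and
$$\operatorname{Tor}_1^R(k,N)=\operatorname{Tor}_1^{k[\epsilon]/(\epsilon^2)}(k,\bar N)=0.$$
So $N$ is free.

Direct limits of projective $R$-modules are projective. Hence $M_1$ is not a direct limit of finitely generated modules from $\mathcal A$. ∎

## 5. Posets, tensor powers and groups

### The poset

Let $\mathcal P$ consist of the following subsets of $\{1,\dots,7\}$, ordered by inclusion:
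$$a=12,\quad b_1=13,\quad b_2=14,\quad b_3=23,\quad e=45,$$
$$y=12346,\quad z=1256,\quad c=123456,\quad d=123457.$$
Its covering relations are
$$a<y<c,\qquad a<z<c,\qquad b_i<y,\qquad e<c,\qquad a,b_1,b_2,b_3,e<d .$$
The only commutativity condition on a representation comes from the square $a,y,z,c$. The incidence algebra $\Lambda=k\mathcal P$ has global dimension two.

Define a tame chain $M$ of $\Lambda$-modules as follows. Put $X^3$ at $y$, zero at $z$, and $X$ at the other vertices. Let $a<y$ act by $\alpha$, let $y<c$ act by $\beta$, and let $b_i<y$ act by the $i$-th inclusion. Let $e<c$ and the five maps to $d$ be identities.

To any representation $N$ associate the following complexes, each ending in homological degree zero:

1. $N_e\to N_c$, and $N_v\to N_d$ for $v=a,b_1,b_2,b_3,e$;
2. $N_{b_1}\oplus N_{b_2}\oplus N_{b_3}\to N_y$;
3. the total complex $N_a\to N_y\oplus N_z\to N_c$ of the square.

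Their direct sum is $K\otimes_\Lambda N$, for a bounded complex $K$ of finitely generated projective right $\Lambda$-modules. By construction, $K\otimes_\Lambda M_r$ is acyclic for all $r$.

An indecomposable projective representation has value $k$ on a set $\{w:w\ge v\}$ and value zero elsewhere. For such $N$, the listed complexes have homology only in degree zero. So $K$ is a projective resolution of a module.

**Lemma 5.1.** *Let $Y$ be a complex of $\Lambda$-modules. If $H_i(Y)$ is finite-dimensional and $H_i(K\otimes_\Lambda Y)=H_{i+1}(K\otimes_\Lambda Y)=0$, then $H_i(Y)=0$.*

*Proof.* A chain map is bijective on $H_i$ if its cone has no homology in degrees $i$ and $i+1$. Put $h_v=\dim H_i(Y_v)$.

The complexes of the first kind show that $h_v$ has a common value $h$ for all $v\ne y,z$. The second gives $h_y=3h$. The third is the cone of the map $\operatorname{cone}(Y_a\to Y_y\oplus Y_z)\to Y_c$. So
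$$H_i(Y_a)\to H_i(Y_y)\oplus H_i(Y_z)\to H_i(Y_c)$$
is exact. Thus $3h+h_z\le2h$, and all $h_v$ vanish. ∎

Call a complex *degreewise finite* if each of its homology groups is finite-dimensional.

**Proof of Theorem B(1).** By Lemma 3.1, $\mathcal X=\operatorname{Loc}(M_r:r\in\mathbb R)$ is a nonzero smashing subcategory of $D(\Lambda)$. The functor $K\otimes_\Lambda-$ vanishes on it. By Lemma 5.1, $\mathcal X$ contains no nonzero degreewise finite complex. ∎

### Tensor powers

Choose an arrow of $\Gamma$ that is not a loop. Together with the vertex idempotents it spans a subalgebra $\Delta\cong kA_2\times k^m$, where $kA_2$ is the incidence algebra of $\{0<1\}$. Killing all other arrows gives a retraction $\Gamma\to\Delta$ with nilpotent kernel. Put $\Lambda'=\Delta^{\otimes7}$ and $\Pi=\Gamma^{\otimes7}$. Then $\Lambda'$ has finite global dimension, and the inclusion $\Lambda'\to\Pi$ has a retraction with nilpotent kernel.

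The direct factor $(kA_2)^{\otimes7}$ of $\Lambda'$ is the incidence algebra of the poset of all subsets of $\{1,\dots,7\}$. So $\Lambda=f\Lambda'f$ for an idempotent $f$. The functor $\Lambda'f\otimes^{\mathbf L}_\Lambda-$ is fully faithful and preserves coproducts and compact objects. It has left inverse $Y\mapsto fY$.

Let $\mathcal X'\subseteq D(\Lambda')$ be the essential image of $\mathcal X$. It is nonzero and generated by a set. It is smashing by (S1) and (S2), and it contains no nonzero degreewise finite complex.

**Lemma 5.2.** *Let $\mathcal T$ be compactly generated. Let $F:D(\Lambda')\to\mathcal T$ and $G:\mathcal T\to D(\Lambda')$ be exact functors preserving coproducts. Suppose that:*

- *$F$ preserves compact objects;*
- *$G$ sends nonzero compact objects to nonzero degreewise finite complexes;*
- *$GF(Y)$ is a nonempty direct sum of shifts of $Y$, for every $Y$.*

*Then $\operatorname{Loc}(F\mathcal X')$ is a compact-free smashing subcategory.*

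*Proof.* Its right orthogonal is the preimage of $\mathcal X'^\perp$ under the right adjoint of $F$. So it is smashing by (S1) and (S2). By the third condition it is nonzero, and $G$ maps it into $\mathcal X'$. The second condition then excludes nonzero compact objects. ∎

**Proof of Theorem B(2).** Take $F=\Pi\otimes^{\mathbf L}_{\Lambda'}-$ and $G=\Lambda'\otimes^{\mathbf L}_\Pi-$. Then $GF\cong\mathrm{id}$. By Nakayama's lemma, $G$ sends nonzero perfect complexes to nonzero perfect complexes. So Lemma 5.2 applies.

For $(\mathbb P^1)^7$, take $\Gamma$ to be the Kronecker algebra and use the tilting bundle $(\mathcal O\oplus\mathcal O(1))^{\boxtimes7}$. ∎

**Proof of Theorem B(3).** Put $R=\Pi\otimes\Gamma'$ and $\bar\Gamma'=\Gamma'/\operatorname{rad}\Gamma'$. Identify $D(\Lambda')$ with the homotopy category of complexes of projectives, and use (S3) for $R$. Let $C$ be a complete resolution of a non-projective finite-dimensional $\Gamma'$-module. Define
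$$F(Y)=(\Pi\otimes_{\Lambda'}Y)\otimes C,\qquad G(Q)=(\Lambda'\otimes\bar\Gamma')\otimes_RQ .$$

The complex $F(Y)$ is acyclic and consists of projective $R$-modules. Since $F(\Lambda')$ is a complete resolution of a finite-dimensional module, $F$ preserves compact objects. Also $GF(Y)=Y\otimes(\bar\Gamma'\otimes_{\Gamma'}C)$, and the second factor is not acyclic. Clearly $G$ sends compact objects to degreewise finite complexes.

Suppose that $G(Q)$ is acyclic. It is a complex of projective $\Lambda'$-modules, so it is contractible over $\Lambda'$. Hence
$$(R/\operatorname{rad}R)\otimes_RQ=(\Lambda'/\operatorname{rad}\Lambda')\otimes_{\Lambda'}G(Q)$$
is acyclic, and $Q$ resolves a projective module. So Lemma 5.2 applies. ∎

**Proof of the Corollary.** If $G$ is $p$-nilpotent, so is $G^n$. Each block of $k[G^n]$ is then Morita equivalent to the group algebra of a $p$-group [Pu]. For a $p$-group every localizing subcategory is a tensor ideal, so the conjecture holds by [BIK, §11].

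Suppose that $G$ is not $p$-nilpotent. Then $\operatorname{Ext}^1_{kG}(k,N)\ne0$ for some nontrivial simple module $N$. Indeed, otherwise the projective cover of $k$ has only trivial composition factors. Then $O^p(G)$ acts trivially on a nonzero projective module and has order prime to $p$, a contradiction.

So the basic algebra $\Gamma$ of $kG$ has an arrow that is not a loop. Apply Theorem B(3) with $\Gamma'=\Gamma^{\otimes(n-7)}$. ∎

## 6. Proof of Theorem C

The class of a cotilting right module $C$ is $\mathcal C=\{N:\operatorname{Ext}^{>0}(N,C)=0\}$. Over a finite-dimensional algebra $R$ of finite global dimension, $C$ is of *cofinite type* if $\mathcal C$ is the $\operatorname{Tor}_{>0}$-orthogonal of a set of finite-dimensional left modules. We use two known results for such $R$.

- A class is a cotilting class if and only if it is resolving and closed under products, direct limits and pure submodules ([APST, Proposition 3.14]; see also [GT, Chapter 15]).
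- The complexes $Y$ with $\operatorname{Hom}(Y,\Sigma^iC)=0$ for all $i\ne0$ form the heart $\mathcal H$ of a t-structure. This heart is a Grothendieck category derived equivalent to $R$ [St2]. The modules in $\mathcal H$ are exactly those in $\mathcal C$.

Keep $\Lambda$, $K$ and $M$ from Section 5. Let $R=\Lambda\otimes kA_2$, the incidence algebra of $\mathcal P\times\{0<1\}$. A left $R$-module is a homomorphism $f$ of left $\Lambda$-modules. Consider the tame chain $Z_r=(M_r\to0)$ and the class of right modules
$$\mathcal C=\{N:\operatorname{Tor}_i^R(N,Z_r)=0\text{ for all }i>0\text{ and all }r\}.$$

**$\mathcal C$ is a cotilting class.** It is resolving and closed under direct limits and pure submodules. Let $N=\prod N_j$ with $N_j\in\mathcal C$. For $r<q<s$, factor the transition maps as
$$Z_r\to E\to Z_q\to E'\to Z_s$$
with $E,E'$ finite-dimensional. The map $\operatorname{Tor}_i(N,E)\to\operatorname{Tor}_i(N,E')$ is the product of the corresponding maps for the $N_j$. For $i>0$ these factor through $\operatorname{Tor}_i(N_j,Z_q)=0$. So $\operatorname{Tor}_i(N,Z_r)\to\operatorname{Tor}_i(N,Z_s)$ is zero. Taking the direct limit over $r<s$ gives $N\in\mathcal C$.

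**$\mathcal C$ is not of cofinite type.** Let $\varepsilon_0,\varepsilon_1$ be the vertex idempotents of $kA_2$ and $\theta=\varepsilon_1\theta\varepsilon_0$ its arrow. Define a $\Lambda$-$R$-bimodule $W$ by
$$0\to\varepsilon_0R\xrightarrow{\ \theta\ }\varepsilon_1R\to W\to0 .$$
Then $W\otimes_R^{\mathbf L}f\simeq\operatorname{cone}(f)$. As a left $\Lambda$-module, $W$ is free of rank one. So $K\otimes_\Lambda W$ is quasi-isomorphic to a right $R$-module $W'$, and
$$W'\otimes_R^{\mathbf L}f\simeq K\otimes_\Lambda\operatorname{cone}(f).$$
The cone of $Z_r$ is $\Sigma M_r$. Hence $W'\in\mathcal C$ and $W\notin\mathcal C$.

Let $f$ be a finite-dimensional left module that is $\operatorname{Tor}_{>0}$-orthogonal to $\mathcal C$, and hence to $W'$. Lemma 5.1 with $i=1$ gives $H_1(\operatorname{cone}f)=0$. So $f$ is also $\operatorname{Tor}_{>0}$-orthogonal to $W$. Since $W\notin\mathcal C$, no set of such modules defines $\mathcal C$.

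**The heart.** Let $J$ be the kernel in $\mathcal H$ of $\theta:\varepsilon_0R\to\varepsilon_1R$. If $J$ were zero, the cone $W$ would lie in $\mathcal H$, hence in $\mathcal C$. So $J\ne0$. Let $B$ be a finitely generated object of $\mathcal H$. We show that $\operatorname{Hom}(B,J)=0$.

First, $\operatorname{Hom}(B,P)$ is finite-dimensional for $P=\varepsilon_0R$. Indeed, a sequence of maps $B\to P$ defines a map to $P^{\mathbb N}=P\otimes k^{\mathbb N}$. A basis of $k^{\mathbb N}$ exhibits this module as a coproduct of copies of $P$ in the derived category, and hence in $\mathcal H$. The map factors through a finite subcoproduct. So the sequence spans a finite-dimensional space.

Now put $Y=\mathbf R\!\operatorname{Hom}_R(B,W)$, a complex of left $\Lambda$-modules. Negative Ext groups between objects of a heart vanish. Therefore
$$H_1(Y)=\ker\bigl(\operatorname{Hom}(B,\varepsilon_0R)\to\operatorname{Hom}(B,\varepsilon_1R)\bigr)=\operatorname{Hom}(B,J),$$
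which is finite-dimensional. For the same reason, $K\otimes_\Lambda Y\simeq\mathbf R\!\operatorname{Hom}_R(B,W')$ has no homology in positive degrees. Lemma 5.1 gives $\operatorname{Hom}(B,J)=0$. ∎

## 7. Proof of Theorem D

The passage to a commutative ring uses infinite-dimensional shift operators, so we cannot count dimensions. We use nilpotence instead.

### Wide subcategories and defects

Call a class $\mathcal W$ of modules **wide** if it is closed under kernels, cokernels, extensions, products and direct sums. If the four outer terms of a five-term exact sequence lie in $\mathcal W$, then so does the middle term.

A wide class is closed under direct limits, and hence under ultrapowers. It is also closed under pure submodules. To see this, let $N'\subseteq N$ be pure with $N\in\mathcal W$. Some ultrapower $(N')^{\mathcal U}$ is pure injective [Pr, §4.2], so the diagonal map of $N'$ extends to $g:N\to(N')^{\mathcal U}\subseteq N^{\mathcal U}$. Then $N'$ is the equalizer of $g$ and the diagonal map of $N$.

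Put
$$V=k[v_0,v_1,\dots]/(v_0^2,\ v_n-v_{n+1}^2\ (n\ge0)),\qquad\mathfrak m=\bigcup_nv_nV .$$
This ring is the union of the rings $k[v_n]/(v_n^{2^{n+1}})$. So each $v_n$ is nilpotent and $v_0\ne0$.

A $k$-linear functor $F$ from $V$-modules to vector spaces sends $U\otimes V$-modules to $U$-modules, for any $k$-algebra $U$. Call $F$ **residual** if it sends multiplication by each element of $\mathfrak m$ to zero.

**Lemma 7.1.** *Let $D$ be a complex of $V$-modules. If $F(D)$ is acyclic for every residual $F$, then $D$ is acyclic.*

*Proof.* Put $\overline{\operatorname{Hom}}=\operatorname{Hom}_V/\mathfrak m\operatorname{Hom}_V$, and write $\equiv$ for equality in this quotient. Fix $i$ and consider the residual functor
$$F=\operatorname{coker}\bigl(\overline{\operatorname{Hom}}(D^{i+1},-)\to\overline{\operatorname{Hom}}(D^i,-)\bigr).$$
The identity of $D^i$ gives a cycle in $F(D)$, hence a boundary. Doing this for all $i$, we obtain maps $h,g$ of degree $-1$ with $1\equiv dh+gd$.

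It follows that $dhd\equiv d\equiv dgd$. So $s=gdh$ satisfies $ds+sd\equiv1$. In each degree, $ds+sd$ has the form $1+v_n\varphi$, which is invertible. Thus $D$ has a null-homotopic automorphism. ∎

A **defect** of a $k$-algebra $U$ is a pair $(\mathcal W,E)$, consisting of a wide class $\mathcal W$ of $U$-modules and a $U\otimes V$-module $E$, such that $E\notin\mathcal W$ but $F(E)\in\mathcal W$ for every residual $F$.

Defects can be transferred as follows. Let $\mathcal V$ be a wide class of $U'$-modules, and let $\Phi$ be an exact functor from $\mathcal V$ to $U$-modules that preserves products and direct sums. Then $\Phi^{-1}\mathcal W$ is wide. Suppose that a $U'\otimes V$-module $E'$ satisfies
$$F(E')\in\mathcal V\quad\text{and}\quad\Phi F(E')\cong F(E)\tag{4}$$
for all $k$-linear $F$, including the forgetful functor. Then $(\Phi^{-1}\mathcal W,E')$ is a defect of $U'$.

### Step 1: a finitely presented monoid algebra has a defect

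Take the monoid with generators $a,b,t,a',b',t_1,t_2,s$ and relations
$$a't_1=ta',\qquad t_2b'=b't,\qquad a'b'=ba,\qquad t_1t_2=t_2t_1,$$
$$a=aa's,\qquad st=t_1t_2s,\qquad sb=t_1t_2b'b .$$
The elements $c_n=at^nb$ satisfy
$$c_n=aa'st^nb=aa't_1^{n+1}t_2^{n+1}b'b=at^{n+1}a'b't^{n+1}b=c_{n+1}^2 .$$
Hence the class $\mathcal W$ of modules killed by all $c_n$ is closed under extensions, and so it is wide.

Let $E=V\oplus V[z]\oplus V[z_1,z_2]$. Let $t$ be multiplication by $z$ on the second summand, and let $t_1,t_2$ be multiplication by $z_1,z_2$ on the third. Define the other operators $V$-linearly by this table.

| Operator | Source and target | Formula |
|---|---|---|
| $b$ | $V\to V[z]$ | $1\mapsto1$ |
| $a$ | $V[z]\to V$ | $z^n\mapsto v_n$ |
| $b'$ | $V[z]\to V[z_1,z_2]$ | $z^n\mapsto z_2^n$ |
| $a'$ | $V[z_1,z_2]\to V[z]$ | $z_1^iz_2^j\mapsto v_jz^i$ |
| $s$ | $V[z]\to V[z_1,z_2]$ | $z^n\mapsto(z_1z_2)^{n+1}$ |

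Each of the eight operators is zero on the remaining summands. The seven relations hold on monomials; for example, $aa's(z^n)=v_{n+1}^2=v_n$. The element $c_n$ acts as $v_n$ times the projection onto $V$. Thus $E\notin\mathcal W$, while $F(E)\in\mathcal W$ for every residual $F$.

### Step 2: $(kA_2)^{\otimes n}$ has a defect for some $n$

By adding generators, present the monoid using a finite generating set that contains $1$, and finitely many relations of the form $gh=l$. Include the relations $1g=g$ and $g1=g$ for every generator $g$.

Form a finite poset $\mathcal Q$ with the following elements:

- minimal elements $0,1,2$;
- an element $g_{ij}$ above $i$ and $j$, for each generator $g$ and each pair $0\le i<j\le2$;
- an element $\rho$ above $h_{01},g_{12},l_{02}$, for each relation $\rho:gh=l$.

Label the cover $i<g_{ij}$ by $g$. For $\rho:gh=l$, label the cover $h_{01}<\rho$ by $g$. Label all other covers by $1$. Placing $E$ at every element and letting the labels act defines a representation $E'$ of $\mathcal Q$.

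Let $\mathcal V$ be the wide class of representations $N$ in which all covers labelled $1$ act invertibly. For $N\in\mathcal V$ put
$$[g]_{ij}=N(j<g_{ij})^{-1}N(i<g_{ij}):N_i\to N_j .$$
For a relation $\rho:gh=l$ we have $[g]_{12}[h]_{01}=[l]_{02}$. Indeed, after composition with the invertible map $N_2\to N_\rho$, both sides become the structure map $N_0\to N_\rho$.

Identify $N_0,N_1,N_2$ by the compatible isomorphisms $[1]_{ij}$. The relations $1g=g=g1$ give $[g]_{01}=[g]_{02}=[g]_{12}$. These operators make $N_0$ a module $\Phi(N)$ over the monoid, and (4) holds. So $k\mathcal Q$ has a defect.

Now embed $\mathcal Q$ as a full subposet of a Boolean lattice $\{0<1\}^n$, by sending each element to its down-set. By Kan extension, every representation of $\mathcal Q$ in $V$-modules is the restriction of a representation of this lattice. Taking $\Phi$ to be restriction transfers the defect to $(kA_2)^{\otimes n}$.

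### Step 3: a tensor power of a free algebra has a defect

Let $A=k\langle p_0,q_0,p_1,q_1,u\rangle$. Let $\mathcal V$ be the wide class of $A^{\otimes n}$-modules on which the elements $p_0q_0$ and $p_1q_1$ of every tensor factor act invertibly. On $N\in\mathcal V$, the $j$-th factor gives idempotent operators
$$f_i^{(j)}=1-q_i(p_iq_i)^{-1}p_i\qquad(i=0,1).$$

Define a representation $\Phi(N)$ of $\{0<1\}^n$ by placing $f^{(1)}_{i_1}\cdots f^{(n)}_{i_n}N$ at $(i_1,\dots,i_n)$. The maps in direction $j$ are $f_1^{(j)}u^{(j)}f_0^{(j)}$. The squares commute because operators from different factors commute. The functor $\Phi$ is exact and preserves products and direct sums.

Let $(\mathcal W,E)$ be the defect from Step 2. On $k[z]$, let $q$ be multiplication by $z$ and let $p$ be the backward shift. Then $pq=1$, and $1-qp$ is the projection onto $k$. Make $E'=E\otimes k[z]^{\otimes n}$ an $A^{\otimes n}$-module by setting, in each factor,
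$$p_i\mapsto\varepsilon_i\otimes p+(1-\varepsilon_i)\otimes1,\qquad q_i\mapsto\varepsilon_i\otimes q+(1-\varepsilon_i)\otimes1,\qquad u\mapsto\theta\otimes1 .$$
Here $\varepsilon_i,\theta\in kA_2$ are as in Section 6. On $E'$ we have $p_iq_i=1$ and $f_i=\varepsilon_i\otimes(1-qp)$. Additive functors preserve images of idempotents, so (4) holds.

From now on, $(\mathcal W,E)$ denotes the resulting defect of $A^{\otimes n}$. Write $u_{j1},\dots,u_{j5}$ for the generators of the $j$-th factor, and put $u_{j0}=1$.

### Step 4: the commutative ring and the smashing subcategory

Put
$$Q=k[y_0,\dots,y_5]/(y_0,\dots,y_5)^2,\qquad T=\bigl(Q\ltimes\operatorname{Hom}_k(Q,k)\bigr)^{\otimes n},\qquad R=T[\epsilon]/(\epsilon^2).$$
Then $R$ is a finite-dimensional commutative Gorenstein local algebra. Write $y_{js}$ for the element $y_s$ of the $j$-th factor.

The ring $R$ maps onto $Q^{\otimes n}$. Killing the other variables, it maps onto $k[y_{js}]/(y_{js}^2)$. For an $R$-module $N$ put $H_i=\operatorname{Tor}^R_i(k,N)$. The exact sequence of $R$-modules
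$$0\to k\to k[y_{js}]/(y_{js}^2)\to k\to0$$
gives natural connecting maps $\partial_{js}:H_3\to H_2$ and $\partial_{js}:H_2\to H_1$.

For $j\ne j'$, the tensor product over $k$ of two such sequences is a $3\times3$ diagram of $R$-modules. Its connecting maps anticommute:
$$\partial_{js}\partial_{j's'}=-\partial_{j's'}\partial_{js}\qquad(j\ne j').\tag{5}$$
Let $\mathbb H(N)$ be the resulting representation, with spaces $H_3,H_2,H_1$, of the quiver with arrows $\partial_{js}$ and relations (5).

Let $\mathcal V$ be the wide class of representations of this bound quiver in which all $\partial_{j0}$ are invertible. For such a representation, put $u_{js}=\partial_{j0}^{-1}\partial_{js}$ on $H_3$ and on $H_2$. If $\partial=\partial_{j's'}$ with $j'\ne j$, then (5) gives
$$\partial_{j0}\,\partial\,u_{js}=-\partial\,\partial_{js}=\partial_{js}\,\partial ,$$
that is, $\partial u_{js}=u_{js}\partial$. Applying this to $\partial_{j'0}$ and $\partial_{j's'}$ shows that $u_{js}$ and $u_{j's'}$ commute on $H_3$. So $H_3$ is an $A^{\otimes n}$-module. This defines an exact functor $\Phi$ on $\mathcal V$ that preserves products and direct sums.

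Put
$$\mathcal B=\{N:\mathbb H(\Omega^iN)\in\Phi^{-1}\mathcal W\text{ for all }i\in\mathbb Z\}.$$
The functor $\mathbb H$ is homological on $\operatorname{StMod}R$, and $\Phi^{-1}\mathcal W$ is wide. So $\mathcal B$ is thick in $\operatorname{StMod}R$.

We may take $\Omega N=\ker(R\otimes N\to N)$ and $\Omega^{-1}N=\operatorname{coker}(N\to\operatorname{Hom}_k(R,N))$. Then every $\mathbb H\Omega^i$ commutes with products and direct limits, and hence preserves pure monomorphisms. So $\mathcal B$ is closed under products, direct limits and pure submodules.

A class closed under products and pure submodules is preenveloping [RS]. In a triangulated category with split idempotents, the inclusion of a preenveloping thick subcategory has a left adjoint (the dual of [N2, Proposition 1.4]). Therefore $\mathcal X={}^\perp\mathcal B$ is smashing, with $\mathcal X^\perp=\mathcal B$. By Lemma 2.1, the corresponding cotorsion pair $(\mathcal A,\mathcal B)$ satisfies the hypotheses of the Krause–Solberg conjecture.

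### Step 5: finitely generated modules do not determine $\mathcal B$

Let $\mathrm{Cl}$ be the $2^n$-dimensional algebra generated by pairwise anticommuting elements $\gamma_1,\dots,\gamma_n$ with $\gamma_j^2=1$. For an $A^{\otimes n}$-module $Y$, consider the operator
$$\delta=\sum_{j=1}^n\sum_{s=0}^5y_{js}\otimes\gamma_j\otimes u_{js}\qquad\text{on}\qquad N(Y)=T\otimes\mathrm{Cl}\otimes Y .$$
In $\delta^2$, the terms with equal indices $j$ vanish and the others cancel in pairs. So letting $\epsilon$ act as $\delta$ makes $N(Y)$ an $R$-module.

This module has a complete resolution with all terms $R\otimes\mathrm{Cl}\otimes Y$ and differentials alternately $\epsilon-\delta$ and $\epsilon+\delta$. Indeed, for $v,v'\in T\otimes\mathrm{Cl}\otimes Y$, the element $v+\epsilon v'$ is killed by $\epsilon\mp\delta$ exactly when $v=\pm\delta v'$, that is, when it equals $(\epsilon\pm\delta)v'$. The cokernel of $\epsilon-\delta$ is $N(Y)$.

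Computing with this resolution, the three spaces of $\mathbb H(\Omega^iN(Y))$ all equal $\mathrm{Cl}\otimes Y$. The maps are $\partial_{js}=\pm\gamma_j\otimes u_{js}$, with a sign independent of $j$ and $s$. So this representation lies in $\mathcal V$, and $\Phi$ sends it to $Y^{2^n}$. Consequently
$$N(Y)\in\mathcal B\iff Y\in\mathcal W .$$
In particular, $N=N(E)$ is not in $\mathcal B$.

Let $C\in\mathcal A$ be finitely generated, and let $P$ be a complete resolution of $C$ by finitely generated free modules. Then $D=\operatorname{Hom}_R(P,N)$ is a complex of $V$-modules. For a residual functor $F$, $k$-linearity gives
$$F(D)\cong\operatorname{Hom}_R\bigl(P,N(F(E))\bigr).$$
This complex is acyclic, because $N(F(E))\in\mathcal B$. By Lemma 7.1, $D$ is acyclic.

So $N$ is right orthogonal to all compact objects of $\mathcal X$, but $N\notin\mathcal X^\perp$. Hence $\mathcal X$ is not generated by compact objects.

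Finally, write $(-)^*$ for the $k$-dual. We have $\operatorname{Tor}_1^R(N^*,C)=\operatorname{Ext}^1_R(C,N)^*=0$ for every finitely generated $C\in\mathcal A$. Suppose that every $M\in\mathcal A$ were a direct limit of such modules. Then
$$\operatorname{Ext}^1_R(M,N^{**})=\operatorname{Tor}_1^R(N^*,M)^*=0$$
for all $M\in\mathcal A$, so $N^{**}\in\mathcal B$. Its pure submodule $N$ would then lie in $\mathcal B$, a contradiction. ∎

## 8. The analogue for torsion pairs

The following statement is [BHPST, Conjecture 1.9]. The proof adapts Whitehead's construction of projective modules [Wh].

**Proposition 8.1.** *Over any ring, if both classes of a torsion pair $(\mathcal T,\mathcal F)$ are definable, then $\mathcal T$ has enough pure projective modules.*

*Proof.* By [BHPST, §1], it suffices to give each finitely presented module $C_0$ a pure projective $\mathcal T$-preenvelope.

The torsion radical $t$ is defined by a pp formula [BHPST, Theorem 1.4]. So, for a finitely presented module $C_n$, the maps $C_n\to N$ with image in $t(N)$ are described by a pp formula. A free realization of this formula [Pr, §1.2] is a map $f_n:C_n\to C_{n+1}$, with $C_{n+1}$ finitely presented, such that a map $C_n\to N$ factors through $f_n$ exactly when its image lies in $t(N)$. Iterate this construction and put $C=\varinjlim C_n$.

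Since $f_n(C_n)\subseteq t(C_{n+1})$, we have $C\in\mathcal T$. Every map from $C_n$ to a module in $\mathcal T$ extends step by step to $C$. In particular, $C_0\to C$ is a $\mathcal T$-preenvelope.

Apply the same extension property to $f_n:C_n\to t(C_{n+1})$. It shows that $f_n$ factors through $C_n\to C_m$ for every $m>n$. Thus $C$ is a countably presented Mittag-Leffler module, and hence pure projective. ∎
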